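# There are $O(d^{0.4165})$ quartic fields of discriminant $d$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Klüners proved that there are $O_\epsilon(d^{1/2+\epsilon})$ quartic fields of absolute discriminant $d$. We lower the exponent unconditionally to $0.4165=\frac5{12}-\frac1{6000}$. The first step applies to every number field of degree $n$ with enough small primes of degree one. It improves the Ellenberg–Venkatesh saving for $\ell$-torsion in the class group from $1/(2\ell(n-1))$ to $1/(2\ell)$, which leads to the exponent $5/12$. The second step passes below $5/12$ by showing that few cubic norm forms take many sixth-power values at small points.

## 1. Introduction

For a number field $F$, let $D_F$ be the absolute value of the discriminant and put $h_\ell(F)=|\mathrm{Cl}_F[\ell]|$. Let $N_4(d)$ be the number of isomorphism classes of quartic fields $K$ with $D_K=d$. It is conjectured that $N_4(d)\ll_\epsilon d^\epsilon$.

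### Previous results

Following work of Duke [Du] and the exponent $4/5$ of Michel and Venkatesh [MV], Klüners [Kl] proved
$$N_4(d)\ll_\epsilon d^{1/2+\epsilon}.$$
The hard case is that of $S_4$-fields. To my knowledge this is still the best bound stated in the literature.

Both relevant torsion bounds have since been improved. For quadratic $F$, Ellenberg and Venkatesh [EV] proved $h_3(F)\ll D_F^{1/3+\epsilon}$, and Chan and Koymans [CK] proved $h_3(F)\ll D_F^{0.3194}$. For cubic $M$, Bhargava, Shankar, Taniguchi, Thorne, Tsimerman and Zhao [B+] proved $h_2(M)\ll D_M^{0.2785}$. Multiplying these gives only $N_4(d)\ll d^{0.598}$.

Klüners' argument in effect bounds $N_4(d)$ by the $6$-torsion of a cubic field. For fields of degree $n$ with enough small primes of degree one, for instance under GRH, [EV] gives
$$h_\ell(F)\ll D_F^{\frac12-\frac1{2\ell(n-1)}+\epsilon}.\tag{1}$$
See [Wi] for the obstacles to improving (1) by counting elements of small height. A zero-free half-plane for $\zeta_F$ supplies the required primes. Following [OA], such half-planes have recently been announced for all number fields [CT, Li]; see [FSW] for applications to class groups. Inserting (1) into Klüners' argument would give the exponent $11/24=0.4583\ldots$, so this is the figure to beat.

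### New results

**Theorem 1.** We have $N_4(d)\ll d^{0.4165}$, with an absolute implied constant.

The proof is unconditional and does not use the announced zero-free half-planes.

Call a prime $\mathfrak p\mid p$ of $F$ *of degree one* if $F_{\mathfrak p}=\mathbb Q_p$. In particular such a prime is unramified.

**Theorem 2.** Let $F$ have degree $n\ge2$, let $D=D_F$, and let $\ell,k\geq 1$ be integers. Put $P=D^{1/(2\ell(k+n))}$. If $\mathcal P$ is a nonempty set of primes of degree one and norm at most $2P$, then
$$h_\ell(F)\ll_{n,\ell,k}D^{1/2}(\log D)^{n+k-1}|\mathcal P|^{-k}.$$
In particular, if $\zeta_F(s)\ne0$ for $\Re s>1-\eta$, where $0<\eta\le 1/2$, then
$$h_\ell(F)\ll_{n,\ell,\eta,\epsilon}D^{\frac12-\frac1{2\ell}+\epsilon}.\tag{2}$$

The bound (2) improves (1) for every $n\ge3$. Granting [CT] or [Li], it holds for all number fields.

**Corollary 3.** The number of quartic $S_4$-fields unramified at all primes not dividing $N$ is $O_\epsilon(N^{0.557+\epsilon})$. If $N$ is a power of a prime $p$, it is $O(p^{0.4165})$. The same bounds hold for the number of octahedral newforms of weight one, level $N$ and given character.

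The corresponding bounds are $N^{4/5+\epsilon}$ in [MV], and $p^{1/2}(\log p)^2$ for levels $p$ and $p^2$ in [Kl].

### Method and credits

As in [EV], we bound $h_\ell$ by finding many ideals whose $\ell$-th powers are far apart in the Arakelov class group. Rather than treat all ideals up to a given norm, we build ideals one very small prime at a time. A single short vector in the dual lattice shows that only $O(\log D)$ primes must be avoided at each step (Lemma 2.2). This works up to norm about $D^{1/(2\ell)}$.

Beyond that norm we must count coincidences, as is done for quadratic fields in [HP] and [CK]. Many coincidences produce a ternary norm form with many sixth-power values at small points. We count such forms by applying the determinant method repeatedly to Kummer covers of large degree. The idea of iterating the determinant method on covers comes from Ellenberg, Lawrence and Venkatesh [ELV].

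The use of Gerth's theorem to link $2$-torsion and $3$-torsion is due to Klüners. The high-moment argument of Lemma 5.1 is standard; compare [HP]. I have not optimized the numerical constants.

### Quoted results

Besides standard facts, we use the following.

**(A)** (Landau.) The class number and regulator of a field of degree $n\geq2$ satisfy $h_FR_F\ll_n D_F^{1/2}(\log D_F)^{n-1}$.

**(B)** Let $M$ be a non-cyclic cubic field of discriminant $\delta$, and let $F=\mathbb Q(\sqrt\delta)$. Then $\delta=\operatorname{disc}(F)f^2$, and $MF/F$ is cyclic cubic of conductor $f$ [Ha]. Moreover $h_3(F)\le3^{\omega(f)+1}h_3(M)$ ([Ge, Theorems 3.4 and 3.5]; see [Kl, Theorem 1]).

**(C)** Every cubic field satisfies $h_2(M)\ll D_M^{0.2785}$ [B+]. Every quadratic field satisfies $h_3(F)\ll_\epsilon D_F^{1/3+\epsilon}$ [EV].

**(D)** (Broberg [Br], extending Heath-Brown [HB]; see also [ELV, Theorem 2.6].) Let $Y\subset\mathbb P^N_{\mathbb C}$ be irreducible, of dimension $r\ge1$ and degree $e$. The rational points of $Y$ of height at most $B$ lie on
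$$O_{N,e,\epsilon}\big(B^{(r+1)e^{-1/r}+\epsilon}\big)$$
hypersurfaces of degree $O_{N,e,\epsilon}(1)$, none of which contains $Y$.

Statement (D) is usually given for $Y$ defined over $\mathbb Q$. Otherwise the rational points of $Y$ also lie on a conjugate $Y^\sigma\neq Y$, with $\sigma\in\operatorname{Aut}\mathbb C$. One hypersurface of degree at most $e$ containing $Y^\sigma$ but not $Y$ then suffices.

For $x\in F$ we write $\|x\|=\max_\sigma|\sigma x|$, the maximum being over all complex embeddings. The absolute norm is denoted by $\mathrm N$.

## 2. Rigid ideals and the proof of Theorem 2

Fix $F$ of degree $n\geq2$, with $D=D_F$, ring of integers $\mathcal O$ and different $\mathfrak d$. Fix $\ell\ge1$. The first lemma is a form of the argument of [EV]; compare [KT, CK].

**Lemma 2.1.** The nonzero ideals of $\mathcal O$ can be partitioned into
$$O_n\big(D^{1/2}(\log D)^{n-1}/h_\ell(F)\big)$$
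sets, called *cells*, with the following property. If $\mathfrak a,\mathfrak b$ lie in the same cell and $\mathrm N\mathfrak b\le \mathrm N\mathfrak a$, then $(\mathfrak b\mathfrak a^{-1})^\ell=(x)$ for some $x\in F^\times$ with $\|x\|\le2$.

*Proof.* Give $W=\{(t_\sigma)\in\mathbb R^n:t_{\bar\sigma}=t_\sigma,\ \sum t_\sigma=0\}$ the maximum norm. Define $\lambda:F^\times\to W$ by
$$\lambda(\gamma)=\big(\log|\sigma\gamma|-\tfrac1n\log|\mathrm N\gamma|\big)_\sigma.$$
The lattice $\lambda(\mathcal O^\times)$ has covolume $\asymp_nR_F$. By the theorems of Northcott and Kronecker, its nonzero vectors have length $\gg_n1$. A maximal $1/4$-separated subset of $W/\lambda(\mathcal O^\times)$ therefore has $O_n(R_F)$ elements. So this torus can be partitioned into $O_n(R_F)$ pieces of diameter at most $1/2$.

Choose a representative $\mathfrak c$ of each of the $h_F/h_\ell(F)$ ideal classes that are $\ell$-th powers. Write $\mathfrak a^\ell=\gamma_{\mathfrak a}\mathfrak c$. Define the cell of $\mathfrak a$ by $\mathfrak c$ together with the piece containing $\lambda(\gamma_{\mathfrak a})$. The number of cells is bounded by (A).

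If $\mathfrak a,\mathfrak b$ lie in one cell, some unit multiple $x$ of $\gamma_{\mathfrak b}/\gamma_{\mathfrak a}$ satisfies $|\lambda(x)|\le1/2$. When $\mathrm N\mathfrak b\le \mathrm N\mathfrak a$, this gives $\|x\|\le e^{1/2}|\mathrm Nx|^{1/n}\le2$. ∎

**Definition.** A nonzero integral ideal $\mathfrak a$ is *rigid* if every $x\in\mathfrak a^{-\ell}$ with $\|x\|\le4$ lies in $\mathcal O$.

The ideal $\mathcal O$ is rigid, and every divisor of a rigid ideal is rigid.

**Lemma 2.2.** Let $\mathfrak a$ be rigid. With at most $\log D$ exceptions, $\mathfrak a\mathfrak p$ is rigid for every prime $\mathfrak p$ of degree one whose norm $p$ satisfies
$$(4np^\ell)^n\,(\mathrm N\mathfrak a)^\ell<D^{1/2}.\tag{3}$$

*Proof.* The fractional ideal $\mathfrak a^\ell\mathfrak d^{-1}$ has norm $(\mathrm N\mathfrak a)^\ell/D$. By Minkowski's theorem it contains some $y\ne0$ with
$$\|y\|^n\le(\mathrm N\mathfrak a)^\ell D^{-1/2}.$$
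The integral ideal $\mathfrak e=y\,\mathfrak d\,\mathfrak a^{-\ell}$ has norm at most $D^{1/2}$, so it has at most $\log D$ prime factors. These are the exceptions.

Let $\mathfrak p\nmid\mathfrak e$ be of degree one and satisfy (3). Let $x\in(\mathfrak a\mathfrak p)^{-\ell}$ with $\|x\|\le4$. Then $p^\ell xy\in\mathfrak d^{-1}$, so $\operatorname{Tr}(p^\ell xy)$ is an integer. Its absolute value is at most $4np^\ell\|y\|$, which is less than $1$ by (3). Hence
$$0=\operatorname{Tr}_{F/\mathbb Q}(xy)=\sum_{\mathfrak q\mid p}\operatorname{Tr}_{F_{\mathfrak q}/\mathbb Q_p}(xy).$$

For $\mathfrak q\ne\mathfrak p$, the element $xy$ lies in the local inverse different, so its local trace lies in $\mathbb Z_p$. The term at $\mathfrak p$ therefore lies in $\mathbb Z_p$ as well. Since $F_{\mathfrak p}=\mathbb Q_p$, this says that $v_{\mathfrak p}(xy)\ge0$.

As $\mathfrak p\nmid\mathfrak e\mathfrak d$, we have $v_{\mathfrak p}(y)=\ell v_{\mathfrak p}(\mathfrak a)$. Thus $x\in\mathfrak a^{-\ell}$, and $x\in\mathcal O$ because $\mathfrak a$ is rigid. ∎

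**Lemma 2.3.** Let $k,P,\mathcal P$ be as in Theorem 2, with $D$ large in terms of $n,\ell,k$. Then at most $k|\mathcal P|^{k-1}\log D$ tuples in $\mathcal P^k$ have a non-rigid product.

*Proof.* Suppose $\mathfrak a$ is a product of at most $k-1$ members of $\mathcal P$, and $\mathfrak p\in\mathcal P$. The left side of (3) is then
$$\ll_{n,\ell,k} P^{\ell(k+n-1)}=D^{1/2}P^{-\ell},$$
so (3) holds. In a tuple with non-rigid product, let $i$ be the first index for which $\mathfrak p_1\cdots\mathfrak p_i$ is not rigid. Given $i$ and the earlier entries, Lemma 2.2 leaves at most $\log D$ choices for $\mathfrak p_i$. ∎

*Proof of Theorem 2.* By (A) we may assume that $D$ is large and $|\mathcal P|\ge2k\log D$. Lemma 2.3 then provides at least $|\mathcal P|^k/(2\cdot k!)$ distinct rigid ideals.

These lie in distinct cells. Indeed, suppose that rigid ideals $\mathfrak a,\mathfrak b$ share a cell and $\mathrm N\mathfrak b\le\mathrm N\mathfrak a$. The element $x$ of Lemma 2.1 lies in $\mathfrak a^{-\ell}$, so it is integral. Hence $\mathfrak a\mid\mathfrak b$, and comparing norms gives $\mathfrak a=\mathfrak b$. The bound on the number of cells now proves the first assertion.

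Under the zero-free hypothesis, the explicit formula gives $\psi_F(X)=X+O_{n,\eta}(X^{1-\eta}\log^2(DX))$. For large $D$ we may therefore take $|\mathcal P|\gg P/\log P$. Choosing $k$ large in terms of $\epsilon$ gives (2). ∎

## 3. Decomposable cubic forms with many sixth-power values

Let $\mathbf X=(\mathbb P^2_{\mathbb C})^3$ be the variety of triples $L=(L_1,L_2,L_3)$ of nonzero linear forms in three variables, each taken up to scaling. Embed $\mathbf X$ in $\mathbb P^{26}$ by the Segre map; degrees refer to this embedding. Let $\Omega\subset\mathbf X$ be the open set of linearly independent triples. For $u\in\mathbb C^3$ put
$$\Phi_u(L)=L_1(u)L_2(u)L_3(u).$$
This is a linear form in the Segre coordinates.

**Lemma 3.1.** For each $\Delta$ there is a constant $\mu(\Delta)$ with the following property. Let $Z\subset\mathbf X$ be an irreducible closed subvariety of positive dimension and degree at most $\Delta$ that meets $\Omega$. Suppose $u_1,\dots,u_t\in\mathbb C^3$ satisfy:

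1. no $\Phi_{u_i}$ vanishes identically on $Z$;
2. each $\Phi_{u_i}/\Phi_{u_1}$ is a sixth power in $\mathbb C(Z)$;
3. for $i\ne i'$, the function $L_1(u_i)/L_1(u_{i'})$ is non-constant on $Z$.

Then $t\le\mu(\Delta)$.

*Proof.* We first reduce to curves. Choose a dense open subset $Z^\circ\subset Z\cap\Omega$ on which all $\Phi_{u_i}$ are nonzero and chosen sixth roots in condition 2 are regular. The pairs of points of $Z^\circ$ that are separated by every function in condition 3 form a dense open subset of $Z\times Z$. A general one-dimensional linear section of $Z$ contains such a pair, and it is irreducible by Bertini's theorem. This section inherits all the hypotheses, so we may assume $Z$ is a curve.

Let $C$ be the normalization of $Z$. Its genus $g$ is at most $\Delta^2$. For $j=1,2,3$, the $L_j(u)$ with $u\in\mathbb C^3$ form a space of sections of a line bundle on $C$. The bundle has degree $e_j\le\Delta$, and the space has dimension $\rho_j+1\le3$. By the Plücker formula, this linear series has at most $(\rho_j+1)(e_j+\rho_j(g-1))$ inflection points. At every other point its nonzero members vanish to order at most $\rho_j\le2$.

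Let $S\subset C$ consist of the inflection points of the three series, the zeros of $\det(L_1,L_2,L_3)$, and the zeros of $\Phi_{u_1}$. Then $|S|=O_\Delta(1)$.

At a point outside $S$ the three forms are independent, so at most two of the $L_j(u_i)$ vanish. Hence $\Phi_{u_i}$ vanishes there to order at most $4$. By condition 2 this order is divisible by $6$, so it is zero.

The zero divisor of $L_1(u_i)$ is therefore an effective divisor of degree $e_1\le\Delta$ supported on $S$. There are $O_\Delta(1)$ such divisors. By condition 3, different indices $i$ give different divisors. ∎

**Proposition 3.2.** There is an absolute constant $\mu_0\geq2$ with the following property. Let $B,E\ge1$, let $\mathcal U\subset\mathbb C^3$ be a set of $U$ vectors, and let $\mathcal S$ be a finite index set. Suppose that each $s\in\mathcal S$ is given a point $L^s\in\Omega$ and a subset $\mathcal U_s\subset\mathcal U$ with $|\mathcal U_s|\ge\mu_0$, such that:

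(a) there are $c_s\neq0$ and integers $1\le w_s(u)\le B$ with $\Phi_u(L^s)=c_sw_s(u)^6$ for all $u\in\mathcal U_s$;

(b) for each $\xi\in\mathbb C$, at most $E$ indices $s$ admit distinct $u,u'\in\mathcal U_s$ with $L_1^s(u')/L_1^s(u)=\xi$.

Then $|\mathcal S|\ll E\,U^{197}B^{1/3}$, with an absolute implied constant.

*Proof.* Put
$$a_r=2+\sum_{i=1}^r(9i+1),\qquad b_r=\frac1{81}\sum_{i=1}^r(i+1).$$
We prove the following by induction on $r\le6$.

> *Claim.* Let $Z\subset\mathbf X$ be closed and irreducible, of dimension $r$ and degree at most $\Delta$. If every $|\mathcal U_s|$ exceeds a constant depending only on $r$ and $\Delta$, then
> $$\#\{s:L^s\in Z\}\ll_{\Delta}EU^{a_r}B^{b_r}.$$

Since $a_6=197$ and $b_6=1/3$, the case $Z=\mathbf X$ is the proposition.

Call an index $s$ with $L^s\in Z$ *degenerate* if $L_1(u')/L_1(u)$ is constant on $Z$ for some distinct $u,u'\in\mathcal U_s$. The pair $(u,u')$ determines the constant, so by (b) there are at most $EU^2$ degenerate indices. When $r=0$ every index is degenerate, which proves the base case. Now let $r\ge1$, and consider the non-degenerate indices.

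*Step 1: choosing vectors.* Let $s$ be non-degenerate and fix $u_0\in\mathcal U_s$. By Lemma 3.1, the map
$$\mathcal U_s\to\mathbb C(Z)^\times/\mathbb C(Z)^{\times6},\qquad u\mapsto\Phi_u/\Phi_{u_0},$$
has fibres of size at most $\mu(\Delta)$. We may therefore assume its image has at least $2^{9r}$ elements.

Put $N=9r$. Adjoining a new element to a finite subgroup at least doubles its order. So we can choose $u_1,\dots,u_N\in\mathcal U_s$, with repetitions allowed, such that the functions $f_i=\Phi_{u_i}/\Phi_{u_0}$ generate a subgroup of order at least $2^{9r}$ modulo sixth powers.

There are at most $U^{9r+1}$ possible tuples $(u_0,\dots,u_N)$. Fix one, and consider the indices $s$ for which it was chosen.

*Step 2: a cover of large degree.* Let $Z'\subset\mathbb P^N$ be the closure of the image of $Z$ under $(\Phi_{u_0}:\dots:\Phi_{u_N})$. This map is a linear projection, so $\deg Z'\le\Delta$. The $f_i$ are not all constant, so $r'=\dim Z'$ satisfies $1\le r'\le r$.

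Let $\pi:\mathbb P^N\to\mathbb P^N$ raise each coordinate to the sixth power. It is the quotient by a group of order $6^N$, which permutes the irreducible components $Y$ of $\pi^{-1}(Z')$ transitively. Each $Y$ has dimension $r'$ and function field $\mathbb C(Z')(f_1^{1/6},\dots,f_N^{1/6})$.

By Kummer theory, the degree $e$ of $Y\to Z'$ is the order of the group generated by the $f_i$ modulo sixth powers in $\mathbb C(Z')$. Since $\mathbb C(Z')\subset\mathbb C(Z)$, we have $2^{9r}\le e\le6^N$. The projection formula gives $6^{r'}\deg Y=e\deg Z'$. Hence
$$\deg Y=O_\Delta(1),\qquad(\deg Y)^{1/r'}\ge 2^9/6>85.$$

*Step 3: lowering the dimension.* By (a), the point $(w_s(u_0):\dots:w_s(u_N))$ lies on one of the $Y$. It is rational and has height at most $B$. By (D), with a small fixed $\epsilon$, all these points lie in $O_\Delta(B^{(r+1)/81})$ sets $Y\cap H$, where $H\not\supset Y$ is a hypersurface of degree $O_\Delta(1)$.

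Each $\pi(Y\cap H)$ is a closed subset of $Z'$ of dimension $r'-1$ and total degree $O_\Delta(1)$. Choose a form $G$ of degree $O_\Delta(1)$ that vanishes on it but not on $Z'$. Then $G(\Phi_{u_0},\dots,\Phi_{u_N})$ vanishes at the corresponding points $L^s$, but not identically on $Z$. By Bézout's theorem, it cuts $Z$ in $O_\Delta(1)$ irreducible varieties of dimension $r-1$ and degree $O_\Delta(1)$.

Applying the induction hypothesis to each of these varieties gives
$$\#\{s:L^s\in Z\}\ll_\Delta EU^2+U^{9r+1}B^{(r+1)/81}\cdot EU^{a_{r-1}}B^{b_{r-1}}\ll EU^{a_r}B^{b_r}.$$
All the lower bounds required of $|\mathcal U_s|$ depend only on $r$ and $\Delta$. ∎

## 4. Six-torsion in cubic fields

In Sections 4 and 5 we may assume that $D$ exceeds an absolute constant, since only finitely many cubic fields have bounded discriminant. Put
$$P=D^{1/240000},\qquad\theta=\frac5{12}-\frac{41}{240000}<0.4165.$$
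We write $A\lesssim A'$ if $A\ll_\epsilon D^\epsilon A'$ for every $\epsilon>0$.

Call a cubic field $M$ with $D_M=D$ *good* if at least $P/(20\log P)$ rational primes in $(P,2P]$ lie below a prime of $M$ of degree one. For good $M$, choose exactly one prime of degree one above each of these rational primes, and call the resulting set $\mathcal P_M$. Then $P\lesssim|\mathcal P_M|\le P$.

Apply Theorem 2 with $n=3$ and $(\ell,k)=(2,59997)$ or $(6,19997)$. In both cases $2\ell(k+3)=240000$. So every good field satisfies
$$h_2(M)\lesssim D^{1/4}P^3,\qquad h_6(M)\lesssim D^{5/12}P^3.\tag{4}$$

**Proposition 4.1.** Apart from $\lesssim D^{0.1614}$ exceptions, every good cubic field with $D_M=D$ satisfies $h_6(M)\lesssim D^\theta$.

*Proof.* Fix one field $M$ in each isomorphism class, and fix an ordering $\sigma_1,\sigma_2,\sigma_3$ of its embeddings. Cells and rigidity refer to $\ell=6$. Put
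$$k=19997,\qquad j=44,\qquad m=k+j=20041.$$

Let $\mathcal A_M$ be the set of products of $m$ distinct members of $\mathcal P_M$ for which every divisor with at most $k$ prime factors is rigid. By Lemma 2.3, only $O(|\mathcal P_M|^{m-1}\log D)$ tuples in $\mathcal P_M^m$ have a repeated entry or a $k$-subtuple with non-rigid product. Hence
$$|\mathcal A_M|\gtrsim P^m.\tag{5}$$

A *cluster* is a nonempty intersection of some $\mathcal A_M$ with a cell of $M$. It is *large* if it has at least $\mu_0$ members. Let $\mathcal S$ be the set of large clusters of all good fields with $D_M=D$ taken together. We bound $|\mathcal S|$ by Proposition 3.2.

*Step 1: distinct members of a cluster have fewer than $j$ common prime factors.* Let $\mathfrak b\ne\mathfrak b'$ lie in one cluster, with $\mathrm N\mathfrak b'\le\mathrm N\mathfrak b$, and let $\mathfrak g$ be their greatest common divisor. Lemma 2.1 gives a generator $x$ of $(\mathfrak b'/\mathfrak b)^6$ with $\|x\|\le2$. It lies in $(\mathfrak b/\mathfrak g)^{-6}$ and is not integral. So $\mathfrak b/\mathfrak g$ is not rigid, and it must have more than $k$ prime factors. This proves the assertion.

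In particular, any $j$ distinct primes divide at most one member of a given cluster. So every cluster has at most $P^j$ members.

*Step 2: small coordinate vectors.* Let $s\in\mathcal S$. Let $\mathfrak a$ be a member of $s$ of largest norm, and put $\Lambda=\mathfrak a^{-6}$. For each $\mathfrak b\in s$, choose a generator $x_{\mathfrak b}\in\Lambda$ of $(\mathfrak b/\mathfrak a)^6$ with $\|x_{\mathfrak b}\|\le2$. After a change of sign, $\mathrm Nx_{\mathfrak b}>0$.

Let $\mathfrak a_0$ be a divisor of $\mathfrak a$ with $k$ prime factors. The sublattice $\mathfrak a_0^{-6}$ has index $O(P^{6j})$ in $\Lambda$. Suppose two elements of one coset both satisfy $\|x\|\le2$. Their difference $z$ has $\|z\|\le4$, so it is an algebraic integer because $\mathfrak a_0$ is rigid. There are only $O(1)$ algebraic integers of degree at most $3$ with $\|z\|\le4$. Therefore
$$\#\{x\in\Lambda:\|x\|\le2\}\ll P^{6j}.\tag{6}$$

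Take a reduced basis $\omega_1,\omega_2,\omega_3$ of $\Lambda$, so that $\|\sum t_i\omega_i\|\asymp\max_i|t_i|\,\|\omega_i\|$ with absolute constants. Every integer vector with $|t_i|\le1/(2\|\omega_i\|)$ gives a point counted in (6). Hence $\prod_i\max(1,\|\omega_i\|^{-1})\ll P^{6j}$.

The coordinates of $x_{\mathfrak b}$ satisfy $t_i\ll\|\omega_i\|^{-1}$. Its coordinate vector $u(\mathfrak b)$ therefore lies in
$$\mathcal U=\Big\{t\in\mathbb Z^3:\prod_i\max(1,|t_i|)\le CP^{6j}\Big\}$$
for an absolute constant $C$. This set does not depend on $s$ or $M$, and its size is $U\ll P^{6j}(\log P)^2$.

*Step 3: the hypotheses of Proposition 3.2.* Put
$$\mathcal U_s=\{u(\mathfrak b):\mathfrak b\in s\},\qquad L^s_i(t)=\sum_{h=1}^3t_h\,\sigma_i(\omega_h).$$
The vectors $u(\mathfrak b)$ are distinct, and the three forms are linearly independent. Also
$$\Phi_{u(\mathfrak b)}(L^s)=\mathrm Nx_{\mathfrak b}=(\mathrm N\mathfrak a)^{-6}(\mathrm N\mathfrak b)^6.$$
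So (a) holds with $B=(2P)^m$.

For (b), suppose $\xi=\sigma_1(z)$, where $z=x_{\mathfrak b'}/x_{\mathfrak b}$ for distinct $\mathfrak b,\mathfrak b'\in s$. Then $(z)=(\mathfrak b'/\mathfrak b)^6$. Thus $z$ has nonzero valuation at some $\mathfrak p\in\mathcal P_M$. There are other primes of $M$ above the same rational prime, and $z$ has valuation zero at them. So $z\notin\mathbb Q$.

It follows that $\xi$ determines $M\cong\mathbb Q(\xi)$, then $z$, and then $\mathfrak b/\gcd(\mathfrak b,\mathfrak b')$. By Step 1 there are $O(P^j)$ possibilities for the gcd. Hence there are $O(P^j)$ possibilities for $\mathfrak b$, which determines $s$. So (b) holds with $E\ll P^j$.

*Step 4: conclusion.* Proposition 3.2 gives
$$|\mathcal S|\lesssim P^{j+197\cdot6j+m/3}=P^{1183j+m/3}.$$
By Step 1, the large clusters contain $\lesssim P^{1184j+m/3}$ ideals in total.

Call $M$ *exceptional* if at least half of $\mathcal A_M$ lies in large clusters. By (5), the number of exceptional fields is
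$$\lesssim P^{1184j-2m/3}\le P^{38736}=D^{0.1614}.$$
For any other good field, $\mathcal A_M$ meets at least $|\mathcal A_M|/(2\mu_0)\gtrsim P^m$ cells. Lemma 2.1 then gives $h_6(M)\lesssim D^{1/2}P^{-20041}=D^\theta$. ∎

## 5. Summing over cubic fields of one discriminant

Fix $\delta=\pm D$. Let $\mathcal M$ be the set of isomorphism classes of non-cyclic cubic fields of discriminant $\delta$, and assume it is nonempty. Let $F$ and $f$ be as in (B), and let $G$ be the ray class group of $F$ modulo $f$. Then $|G|\le h_Ff^2\ll D$.

By (B), the Galois closure of each $M\in\mathcal M$ corresponds to a cubic character $\chi_M$ of $G$. Different fields give different characters.

**Lemma 5.1.** The number of $M\in\mathcal M$ that are not good is $\lesssim1$.

*Proof.* Let $\mathcal Q$ be the set of primes in $(P,2P]$ not dividing $D$, so that $|\mathcal Q|\sim P/\log P$. For $\chi\in\widehat G$ put
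$$T(\chi)=\sum_{\mathrm N\mathfrak p\in\mathcal Q}\chi(\mathfrak p),$$
where the sum is over primes of $F$.

If $M$ is not good, at least $0.9|\mathcal Q|$ primes of $\mathcal Q$ are inert in $M$. Such a prime splits in $F$, and $\chi_M$ is a primitive cube root of unity at both factors. It therefore contributes $-1$ to $\Re T(\chi_M)$. Every other prime contributes at most $2$. Hence $|T(\chi_M)|\ge0.7|\mathcal Q|$.

Put $\nu=960000$ and $X=(2P)^\nu$, so that $X\ge D^4$. For a class $c\in G$,
$$\sum_{\mathfrak n\in c}e^{-\mathrm N\mathfrak n/X}=\frac1{|G|}\sum_\chi\bar\chi(c)\,\frac1{2\pi i}\int_{(2)}L(s,\chi)\Gamma(s)X^s\,ds,$$
where the Euler factors at primes dividing $f$ are omitted. Move the contour to $\Re s=1/2$. The $L$-function of the trivial character has residue $O(\log D)$ at $s=1$, and the convexity bound implies $L(\frac12+it,\chi)\ll D(1+|t|)$. So the number of integral ideals in $c$ of norm at most $X$ is
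$$\ll\frac{X\log D}{|G|}+DX^{1/2}\ll\frac{X\log D}{|G|}.$$

By orthogonality, $\sum_\chi|T(\chi)|^{2\nu}$ equals $|G|$ times the number of pairs of $\nu$-tuples of these primes whose products have the same class. There are at most $(2|\mathcal Q|)^\nu$ choices for the first tuple, and each ideal arises from at most $\nu!$ tuples. Thus
$$\sum_\chi|T(\chi)|^{2\nu}\ll|\mathcal Q|^\nu X\log D\ll|\mathcal Q|^{2\nu}(\log D)^{\nu+1}.$$
Only $O((\log D)^{\nu+1})$ characters can therefore satisfy $|T(\chi)|\ge0.7|\mathcal Q|$. ∎

**Proposition 5.2.** We have $\sum_{M\in\mathcal M}h_2(M)\lesssim D^\theta$.

*Proof.* The $3$-rank of $G$ exceeds that of $\mathrm{Cl}_F$ by $O(\omega(f))$. Together with (B), this gives
$$|\mathcal M|\lesssim h_3(F)\lesssim h_3(M)\qquad\text{for every }M\in\mathcal M.\tag{7}$$
Since $h_6=h_2h_3$, every nonempty subset $\mathcal M'\subset\mathcal M$ satisfies
$$\sum_{M\in\mathcal M'}h_2(M)\le|\mathcal M|\max_{M\in\mathcal M'}h_2(M)\lesssim\max_{M\in\mathcal M'}h_6(M).\tag{8}$$

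We split $\mathcal M$ into three parts.

* The fields that are not good contribute $\lesssim D^{0.2785}$, by Lemma 5.1 and (C).
* The exceptional fields of Proposition 4.1 contribute $\lesssim D^{0.1614}D^{1/4}P^3\le D^{0.412}$, by (4).
* The remaining fields contribute $\lesssim D^\theta$, by (8) and Proposition 4.1.

As $\theta>0.416$, the result follows. ∎

## 6. Proofs of Theorem 1 and Corollary 3

Let $M$ be a field of degree at most $3$, and let $S$ be the set of its primes dividing an integer $N$. A quadratic extension of $M$ unramified at the finite primes outside $S$ has the form $M(\sqrt\alpha)$, where $\alpha$ has even valuation outside $S$. The number of such extensions is therefore at most
$$2^{|S|+3}h_2(M)\ll_\epsilon N^\epsilon h_2(M).\tag{9}$$

Let $K$ be a quartic field with Galois group $S_4$ or $A_4$. Inside its Galois closure, let $M$ be the cubic field fixed by the stabilizer of the partition $\{\{1,2\},\{3,4\}\}$. Let $M'$ be the sextic field fixed by the stabilizer of $\{1,2\}$. Then $M'/M$ is quadratic. The field $M'$ has the same Galois closure as $K$, so it determines $K$ up to isomorphism. The field $M$ is cyclic exactly in the $A_4$ case.

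Comparing permutation characters gives $\zeta_K/\zeta=\zeta_{M'}/\zeta_M$. Comparing conductors then gives the classical relation
$$D_K=D_{M'}/D_M=D_M\,\mathrm N(\operatorname{disc}(M'/M)).$$
In particular $D_M\mid D_K$.

*Proof of Theorem 1.* By (9) and Proposition 5.2, the number of quartic $S_4$-fields with $D_K=d$ is
$$\ll_\epsilon d^\epsilon\sum_{D\mid d}\ \sum_{\substack{M\text{ non-cyclic cubic}\\D_M=D}}h_2(M)\ll_\epsilon d^{\theta+3\epsilon}.$$

There are $O_\epsilon(d^\epsilon)$ cyclic cubic fields with $D_M\mid d$. By (9) and (C), the $A_4$-fields contribute $O_\epsilon(d^{0.2785+\epsilon})$.

Every other quartic field is a quadratic extension of a quadratic field. By genus theory and (9), these contribute $O_\epsilon(d^\epsilon)$.

Since $\theta<0.4165$, the theorem follows on taking $\epsilon$ small. ∎

*Proof of Corollary 3.* By (9) it suffices to bound $\sum h_2(M)$ over the non-cyclic cubic fields $M$ unramified outside $N$.

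Suppose first that $N$ is a power of $p$. For counting fields we may take $N=p>3$. The quadratic field $F$ must ramify at $p$, and $v_p(D_M)\le2$. This forces $D_M=p$, and Proposition 5.2 applies.

For general $N$ there are $O_\epsilon(N^\epsilon)$ possible discriminants $\pm D$. For each of them $D\asymp ab^2$ and $D_F\ll a$, where $ab$ is squarefree, prime to $6$, and divides $N$. Thus $D\le aD\ll N^2$.

The fields that are not good contribute $\lesssim D^{0.2785}\ll N^{0.557}$. By (4), (7), (8) and (C), the good fields contribute
$$\lesssim P^3\min\big(D^{5/12},\,a^{1/3}D^{1/4}\big)\le P^3\big(D^{5/12}\big)^{1/6}\big(a^{1/3}D^{1/4}\big)^{5/6}=P^3(aD)^{5/18}.$$
This is $\ll N^{5/9+1/40000}\le N^{0.557}$, which proves the bounds for fields.

By Deligne and Serre [DS], a weight one newform of level $N$ and character $\chi$ is determined by a two-dimensional Artin representation that is unramified outside $N$ and has determinant $\chi$. In the octahedral case, the projective representation is determined up to conjugacy by a quartic $S_4$-field unramified outside $N$. Two lifts with the same determinant differ by a character of order at most $2$ that is unramified outside $N$. There are at most $2^{\omega(N)+1}$ such characters, so the bounds for newforms follow. ∎
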